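\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\dd}{{\rm d}}
\newcommand{\Fi}{\mathbf{1}}
\newcommand{\vep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\tb}{t_{\mathbf b}}
\newcommand{\xb}{x_{\mathbf b}}
\newcommand{\tf}{t_{\mathbf f}}

\begin{document}

\title[Chaos and universality for the Boltzmann equation]{Chaos and universality for the Boltzmann equation with time-periodic boundary temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

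\begin{abstract}
We study the hard-sphere Boltzmann equation in a smooth bounded domain whose wall reflects diffusely at a time-periodic temperature. For nearly constant temperature, solutions near equilibrium are known to converge to a solution with the period of the wall. We prove that without this smallness the response of the gas can be arbitrary. Every continuous self-map of a finite-dimensional ball is reproduced, to any accuracy, by the period map of such a problem, on an invariant set of global bounded solutions. In particular, a periodically heated gas can have subharmonic motions of every order and arbitrarily large topological entropy. The proof derives a finite-dimensional system from the Boltzmann equation in a chain of spherical chambers, and uses the wall temperature as a control for that system.
\end{abstract}

\subjclass[2020]{35Q20, 35B10, 37L15, 37B40}
\keywords{Boltzmann equation, diffuse reflection, time-periodic boundary, chaos, subharmonic solutions, universality}
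\maketitle
\tableofcontents

\section{Introduction}

Consider a gas of hard spheres in a smooth bounded vessel $\Omega\subset\R^3$. The wall is at rest, and its temperature $\theta(t,x)>0$ has period $T$ in time. Does the gas end up moving with the period of the wall? If not, how complicated can its motion be?

The distribution function $F(t,x,v)\ge0$ obeys the Boltzmann equation
\begin{equation}\label{BE}
\pa_tF+v\cdot\nabla_xF=Q(F,F):=Q^+(F,F)-\nu[F]F,\qquad x\in\Omega,\ v\in\R^3.
\end{equation}
With $v'=v-[(v-u)\cdot\omega]\omega$ and $u'=u+v-v'$, the collision terms are
\begin{gather*}
Q^+(F,G)(v)=\int_{\R^3}\int_{\Sp^2}|(v-u)\cdot\omega|F(v')G(u')\,\dd\omega\dd u,\\
\nu[F](v)=2\pi\int_{\R^3}|v-u|F(u)\,\dd u.
\end{gather*}
Let $n(x)$ be the outward normal, and $\gamma_\pm=\{(x,v)\in\pa\Omega\times\R^3:\pm v\cdot n(x)>0\}$. The wall reflects diffusely:
\begin{equation}\label{BC}
F|_{\gamma_-}=\mu_{\theta(t,x)}(v)\int_{u\cdot n>0}F(t,x,u)\,u\cdot n\,\dd u,
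\qquad \mu_\theta(v)=\frac{1}{2\pi\theta^2}e^{-\frac{|v|^2}{2\theta}}.
\end{equation}
We write $\mu=\mu_1$. By a solution we mean a nonnegative function which satisfies \eqref{BE} along almost every characteristic and whose traces satisfy \eqref{BC}.

Near equilibrium the answer to the first question is yes. Guo \cite{Guo} proved convergence to $\mu$ for $\theta\equiv1$. Stable steady states for slightly non-isothermal walls were constructed in \cite{EGKM,DHWZ}; see also \cite{KLT,Med}. Duan, Wang and Zhang \cite{DWZ} treated time-periodic $\theta$ uniformly close to a constant. They obtained a locally unique $T$-periodic solution which attracts all nearby solutions of the same mass. The theory of small periodic sources and forces in the whole space leads to the same picture \cite{U,DUYZ,DN}.

Much less is known under strong driving. Bifurcations of steady states have been established for Taylor--Couette and Rayleigh--B\'enard flows \cite{AN,AEMN}, and chaotic regimes of a rarefied gas have been observed numerically \cite{SRC}. We know of no earlier proof of chaotic dynamics for the Boltzmann equation.

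Our first result says that the period map of \eqref{BE}--\eqref{BC} can imitate any finite-dimensional map. We use the norm
\[
\|F\|_*=\|e^{\frac38|v|^2}F\|_{L^\infty(\Omega\times\R^3)},
\]
which dominates the weighted $L^\infty$ norms of $F/\sqrt\mu$ used in \cite{DWZ}.

\begin{theorem}\label{thm1}
Let $\BB$ be the closed unit ball of $\R^d$, $d\ge1$. Let $\varphi:\BB\to\BB$ be continuous and let $\eta>0$. There exist
\begin{itemize}
\item a bounded connected domain $\Omega$ with $C^\infty$ boundary,
\item a period $T>0$ and a positive $T$-periodic $\theta\in C^\infty(\R\times\pa\Omega)$,
\item an observable $X(F)=\iint\xi(x)F\,\dd v\dd x$ with $\xi\in L^\infty(\Omega;\R^d)$,
\item a convex, weakly compact set $\CK\subset L^1(\Omega\times\R^3)$ of nonnegative functions of equal mass,
\end{itemize}
with the following properties.
\begin{itemize}
\item[(i)] Every $F_0\in\CK$ is the initial value of a global solution of \eqref{BE}--\eqref{BC}, and $\|F(t)\|_*$ is bounded uniformly in $t\ge0$ and $F_0$. The solution is unique among those with $\|F(t)\|_*$ locally bounded. The period map $\CP:F_0\mapsto F(T)$ sends $\CK$ into $\CK$ and is weakly continuous.
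\item[(ii)] $X(\CK)=\BB$, and each of these solutions satisfies
\begin{equation}\label{main}
\big|X\big(F((j+1)T)\big)-\varphi\big(X(F(jT))\big)\big|\le\eta,\qquad j=0,1,2,\dots
\end{equation}
\item[(iii)] For $|Y|<1$ there is $F_Y\in\CK$ with $X(F_Y)=Y$ such that $\CK$ contains every nonnegative function of the same mass which is sufficiently close to $F_Y$ in $\|\cdot\|_*$.
\end{itemize}
\end{theorem}

Although \eqref{main} is approximate, it yields exact symbolic dynamics.

\begin{theorem}\label{thm2}
For every $k\ge2$ there exist $\Omega,T,\theta,\CK$ and a scalar observable $X$ as in Theorem \ref{thm1}, and disjoint compact intervals $I_1,\dots,I_k$, with the following property. For every sequence $(\sigma_j)\in\{1,\dots,k\}^{\Z}$, the problem \eqref{BE}--\eqref{BC} has a solution defined for all $t\in\R$ such that
\[
F(jT)\in\CK,\qquad X(F(jT))\in I_{\sigma_j}\qquad\text{for all }j\in\Z.
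\]
If $(\sigma_j)$ has period $q$, the solution can be taken with period $qT$.

In particular, for every $q\ge1$ there are at least $k^q$ bounded solutions of period $qT$ with the same mass, and for some of them no smaller positive multiple of $T$ is a period. The topological entropy of $\CP$ on $\CK$ is at least $\log k$.
\end{theorem}

The failure to follow the wall is not confined to exceptional initial data.

\begin{corollary}\label{cor}
For every $q\ge2$ there exist $\Omega,T,\theta,X$, disjoint compact intervals $I_l$ indexed by $l\in\Z/q\Z$, and a nonempty set of initial data whose solutions satisfy $X(F(jT))\in I_{j\bmod q}$ for all $j\ge0$. This set is $\|\cdot\|_*$-open among nonnegative functions of a fixed mass. None of these solutions approaches a $T$-periodic function in $L^1$.
\end{corollary}

\begin{remark}
The vessel is a smoothed chain of $2d+1$ slightly overlapping unit balls, so three chambers suffice for chaos. The total mass, and the fraction of time during which $\theta\not\equiv1$, can be made as small as we wish. On the other hand, $\max\theta/\min\theta$ is very large, and the size of the openings depends on $\varphi$ and $\eta$. We make no claim about convex vessels, about other collision kernels, or about the stability of individual periodic solutions.
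\end{remark}

The mechanism is as follows. Let the density be of order $\vep\ll1$, and let the wall be very cold during a fraction $O(\vep)$ of the time. Molecules emitted during these pulses hardly move on the time scale $\vep^{-1}$. When a fast molecule hits a slow one, both come out fast. The fast population therefore multiplies at the expense of the slow one, as in a seasonally forced epidemic (compare \cite{ArS}). If the chambers communicate through openings of area $O(\vep)$, the total mass $m_i$, the slow mass $c_i$ and the fast mass $z_i=m_i-c_i$ in chamber $i$ satisfy in the limit
\begin{equation}\label{ode}
\dot m_i=\sum_{|j-i|=1}(z_j-z_i),\qquad \dot c_i=(a_i(\tau)-c_i)z_i.
\end{equation}
Here $a_i\ge0$ measures the length of the cold pulses and is at our disposal.

We show that the period maps of \eqref{ode} are universal, and then justify the limit on a set which is invariant for all time. The main difficulty is that the slow molecules have a very large phase-space density, so the solutions are not small in $L^\infty$. We control them by a singular velocity weight and by averaging over the pulses.

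Realizing prescribed dynamics inside a given class of equations is an established idea. See Pol\'a\v cik \cite{Po} for parabolic equations, and Tao \cite{Tao} and Torres de Lizaur \cite{TdL} for the Euler equations on manifolds of high dimension. The approximation of maps by controlled flows is studied in \cite{AS}. Our last step is a version of the method of covering relations \cite{ZG}.

Section 2 collects three lemmas. Theorem \ref{thm1} is proved in Section 3, and its consequences in Section 4.

\medskip
\noindent{\it Notations.} The backward and forward exit times from $\Omega$ of the line through $x$ with velocity $v$ are $\tb(x,v)$ and $\tf(x,v)$, and $\xb=x-\tb v$. We put $\dd\gamma=|v\cdot n|\,\dd S\dd v$. Pointwise statements about solutions hold almost everywhere. Constants $C$ are independent of the small parameters $\vep$ and $s$, while $C_\vep$ may depend on them. The symbol $o(1)$ refers to $\vep\to0$ and is uniform in the variables and the solutions considered.

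\section{Preliminaries}

Under the measure $|(v-u)\cdot\omega|\,\dd\omega$, the points $v'$ and $u'$ are antipodal and uniformly distributed on the sphere with diameter $[v,u]$. In particular $Q^+$ is symmetric. We also use Carleman's representation \cite{Ca}
\begin{equation}\label{car}
Q^+(g,h)(v)=2\int_{\R^3}\frac{g(v')}{|v-v'|}\int_{(u'-v)\perp(v'-v)}h(u')\,\dd S(u')\,\dd v'.
\end{equation}
For $0<s\le1$ define
\[
W(v)=e^{-\frac38|v|^2}\Big(1+\frac1{|v|(s+|v|)^{5/2}}\Big).
\]

\begin{lemma}\label{lemW}
For $0<\lambda\le1$ and $s^2\le\theta\le1$,
\begin{gather}
\int W\,\dd v\le Cs^{-\frac12},\qquad \int|v|W\,\dd v\le C,\qquad \int_{|v|>\lambda}W\,\dd v\le C\lambda^{-\frac12},\label{W1}\\
\mu_\theta\le C_1s^{-\frac12}W,\qquad \mu_\theta(v)\le\mu(v)\ \text{ for }|v|\ge2,\label{W2}\\
Q^+(W,W)\le Cs^{-\frac12}|v|W.\label{W3}
\end{gather}
If $h\ge0$ is supported in the ball of radius $2$, then for $|v|\ge3$,
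\begin{equation}\label{W4}
Q^+(h,h)(v)=0,\qquad Q^+(h,W)(v)\le C\|h\|_{L^1}W(v).
\end{equation}
\end{lemma}

\begin{proof}
The bounds \eqref{W1} follow by integration in polar coordinates. For \eqref{W2}, note that $\theta^{-2}e^{-|v|^2/8\theta}\le C(s+|v|)^{-4}$, and that $\mu_\theta(v)$ increases with $\theta\in(0,1]$ when $|v|\ge2$.

In \eqref{car} we always have $|v'|^2+|u'|^2\ge|v|^2$. If $|v|\ge3$ and $|v'|\le2$, then $|v-v'|\ge1$ and $|u'|^2\ge|v|^2-4\ge5$ on the whole plane of integration. This gives \eqref{W4}. Since $Q^+(M,M)=\nu[M]M$ for $M=e^{-3|v|^2/8}$, it also gives \eqref{W3} for $|v|\ge3$.

Let $|v|\le3$. By symmetry we may restrict \eqref{car} to $|u'|\ge|v|/\sqrt2$, at the cost of a factor $2$. The plane integral is then at most $C(s+|v|)^{-3/2}$. Since $W$ is radial, Newton's theorem gives
\[
\int\frac{W(v')}{|v-v'|}\,\dd v'=\int\frac{W(v')\,\dd v'}{\max\{|v|,|v'|\}}
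\le C\min\Big\{\frac{s^{-1/2}}{|v|},s^{-3/2}\Big\}\le\frac{Cs^{-1/2}}{s+|v|}.
\]
The product of the two bounds gives \eqref{W3}.
\end{proof}

For fixed $x$ we have the change of variables
\begin{equation}\label{jac}
\dd v=\tb^{-3}|v\cdot n(\xb)|\,\dd\tb\,\dd S(\xb).
\end{equation}
In a unit ball it turns $\int_{v\cdot n>0}J(t-\tb,\xb)\mu(v)\,v\cdot n\,\dd v$ into
\[
\mathcal RJ(t,x)=\int_{\Sp^2}\int_0^\infty J(t-\tau,x')\,\frac{|x-x'|^4}{8\pi\tau^5}e^{-\frac{|x-x'|^2}{2\tau^2}}\,\dd\tau\dd S(x').
\]
This is the renewal operator of free molecular flow; compare \cite{AG,KLT}. The integral of its kernel in $\tau$ equals $1/4\pi$. The next proof is the argument of Choquet and Deny \cite{CD}.

\begin{lemma}\label{lemR}
If $J_l\to J$ weakly-$*$ in $L^\infty(\R\times\Sp^2)$, then $\mathcal RJ_l\to\mathcal RJ$ locally uniformly. Every bounded solution of $J=\mathcal RJ$ is constant.
\end{lemma}

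\begin{proof}
The kernel, as an element of $L^1(\R\times\Sp^2)$, is uniformly continuous in $(t,x)$. This proves the first claim, and shows that a bounded solution $J$ is uniformly continuous.

For $h\in\R$, the function $D=J(\cdot+h,\cdot)-J$ is also a solution. Suppose that $b=\sup D>0$. After replacing $J$ by a locally uniform limit of its time translates, we may assume that the supremum is attained at $t=0$. The kernel is positive almost everywhere, so $D\equiv b$ for $t<0$. This contradicts the boundedness of $J$. Hence $D\le0$ for every $h$, and $J$ does not depend on $t$. It then equals its mean over $\Sp^2$.
\end{proof}

\begin{lemma}[\cite{GLPS}]\label{lemA}
If $f_l$ and $(\pa_t+v\cdot\nabla_x)f_l$ are bounded in $L^2((0,T)\times\Omega\times\R^3)$ and $\psi\in C_c(\R^3)$, then $\int f_l\psi\,\dd v$ is relatively compact in $L^2_{\rm loc}((0,T)\times\Omega)$.
\end{lemma}

\section{Universality of the period map}

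\subsection{Reduced problem}

Let $N=2d+1$ and $\Fi=(1,\dots,1)\in\R^N$. Products, quotients and functions of vectors are taken componentwise. Put $(\Delta z)_i=\sum_{|j-i|=1}(z_j-z_i)$. The matrix $\Delta$ is symmetric, with kernel $\R\Fi$ and range $V=\Fi^\perp$. Split $V=V_1\oplus V_2$ into orthogonal subspaces of dimension $d$. We identify $V_1$ with $\R^d$, and let $\Pi$ be the orthogonal projection of $\R^N$ onto $V_1$.

Write $m=\bar m\Fi+y$ with $y\in V$, and $a=\bar m\Fi-\alpha$. Then \eqref{ode} becomes
\begin{equation}\label{ode2}
\dot y=\Delta z,\qquad \dot z=\Delta z+(y+\alpha(\tau)-z)z.
\end{equation}
The mean mass $\bar m$ has disappeared. So any bounded control $\alpha$ is compatible with $a\ge0$, once $\bar m$ is taken large enough. For $a\ge0$ the system \eqref{ode} preserves $\sum m_i$ and the inequalities $c\ge0$, $z>0$. Hence \eqref{ode2} has global forward solutions in $\mathcal Y=V\times(0,\infty)^N$.

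\begin{proposition}\label{propODE}
Let $\varphi:\R^d\to\R^d$ be continuous and $\eta>0$. There exist $\beta\in(0,1)$, $\tau_*>0$ and a piecewise constant $\alpha:[0,\tau_*)\to\R^N$ with the following property. If $y(0)=\beta Y$ with $Y\in V$, $|Y|\le1$, and $z(0)\in[\frac12,\frac32]^N$, then the solution of \eqref{ode2} satisfies
\[
|\beta^{-1}y(\tau_*)-\varphi(\Pi Y)|+|z(\tau_*)-\Fi|\le\eta.
\]
\end{proposition}

\begin{proof}
\underline{Step 1}. Call a continuous map $\mathcal Y\to\mathcal Y$ \emph{attainable} if it is a locally uniform limit of solution maps of \eqref{ode2} with piecewise constant controls. This class is closed under composition and under locally uniform limits. For $\lambda,b\in(0,\infty)^N$, $\alpha\in\R^N$ and $\tau>0$, the following maps are attainable:
\begin{align}
(y,z)&\mapsto(y,\lambda z),\label{S1}\\
(y,z)&\mapsto\big(y,\ e^{\tau(\Delta+{\rm diag}(y+\alpha))}z\big),\label{S2}\\
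(y,z)&\mapsto\Big(y+\Delta\log(\Fi+bz),\ \frac z{\Fi+bz}\Big).\label{S3}
\end{align}
In each case we let an auxiliary parameter $h$ tend to $0$.

For \eqref{S1}, use the control $h^{-1}\log\lambda$ for a time $h$. For \eqref{S2}, multiply $z$ by $h$, use the control $\alpha$ for a time $\tau$, and divide $z$ by $h$. For \eqref{S3}, multiply $z$ by $b/h$, use the control $0$ for a time $h$, and divide $z$ by $b/h$. In the last case, the variables $\tilde z=hz/b$ and $\tau/h$ give the limit system $\dot y=\Delta(b\tilde z)$, $\dot{\tilde z}=-b\tilde z^2$, whose time-one map is \eqref{S3}.

\smallskip
\underline{Step 2}. Substitute $y=\beta Y$. Call a continuous self-map of $\mathcal Y$ in the variables $(Y,z)$ \emph{realizable} if it is the locally uniform limit, as $\beta\to0$, of a family of attainable maps written in these variables. This class is again closed under composition and locally uniform limits, and it contains \eqref{S1}. We claim that for $w,q\in V$ and $M>0$ there are realizable maps which act on the states with $z=\rho\Fi$ by
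\begin{align}
(Y,\rho\Fi)&\mapsto(Y,\ \rho e^{w\cdot Y}\Fi),\label{read}\\
(Y,\rho\Fi)&\mapsto(Y+\rho q,\ \rho\Fi),\label{write}\\
(Y,\rho\Fi)&\mapsto\Big(\frac Y{1+M\rho},\ \frac{M\rho}{1+M\rho}\Fi\Big).\label{reset}
\end{align}

For \eqref{read}, choose a positive unit vector $\psi$ and $\tau_0>0$ with $\tau_0\psi^2-w\in\R\Fi$. Put $\alpha=-\Delta\psi/\psi$. By the Perron--Frobenius theorem, $0$ is the largest eigenvalue of $\Delta+{\rm diag}\,\alpha$ and is simple, with eigenvector $\psi$. After adding $\beta\,{\rm diag}\,Y$, this eigenvalue becomes $\beta\psi^2\cdot Y+O(\beta^2)$. Hence \eqref{S2} with $\tau=\tau_0/\beta$ converges to $(Y,e^{w\cdot Y}(\psi\cdot z)\psi)$. Composing with \eqref{S1} gives \eqref{read}. Note that this map sends every $z$ to a multiple of $\Fi$.

For \eqref{write}, choose $b>0$ with $\Delta b=q$, and use \eqref{S3} with $\beta b$ in place of $b$. The limit is $(Y+\Delta(bz),z)$.

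For \eqref{reset}, first apply \eqref{S2} with $\alpha=0$ and $\tau=1/\beta$. Since $Y\perp\Fi$, the largest eigenvalue of $\Delta+\beta\,{\rm diag}\,Y$ is $O(\beta^2)$. Its eigenvector is $\Fi+\beta\zeta+O(\beta^2)$, where $\Delta\zeta=-Y$. Thus $z$ becomes $\rho_\beta(\Fi+\beta\zeta+O(\beta^2))$, where $\rho_\beta$ tends to the mean $\rho$ of the original $z$. Now apply \eqref{S3} with $b=M\Fi$. As $\Delta\Fi=0$, this changes $Y$ into
\[
Y+\frac{M\rho_\beta}{1+M\rho_\beta}\Delta\zeta+O(\beta)\longrightarrow\frac Y{1+M\rho}.
\]
Multiplying $z$ by $M$ gives \eqref{reset}.

\smallskip
\underline{Step 3}. Let $\Phi(Y)=\sum_lq_le^{w_l\cdot Y}$ be a finite sum with $w_l\in V_1$ and $q_l\in V_2$. First make $z=\rho\Fi$ by \eqref{read} with $w=0$. Then, for each $l$, apply \eqref{read} with $w_l$, \eqref{write} with $Mq_l$, and \eqref{read} with $-w_l$. None of these operations changes $\Pi Y$, so the result is $(Y+M\rho\Phi(Y),\rho\Fi)$. Apply \eqref{reset} and let $M\to\infty$. We find that
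\[
(Y,z)\mapsto(\Phi(\Pi Y),\Fi)
\]
is realizable. By the Stone--Weierstrass theorem, the same holds for every continuous $\Phi:V_1\to V_2$. It also holds with $V_1$ and $V_2$ exchanged. Composing one map of each kind, we see that $(Y,z)\mapsto(\varphi(\Pi Y),\Fi)$ is realizable. The proposition follows.
\end{proof}

\subsection{The vessel and the wall temperature}

Fix $\bar m>0$ and a piecewise constant, $\tau_*$-periodic function $a:\R\to(0,\infty)^N$. Constants may depend on $N,\bar m,\tau_*$ and $a$. For small $\vep>0$ set
\[
\kappa=\frac{4\pi}3\int\mu\,\dd v,\qquad r=\sqrt{8\kappa\vep},\qquad s=\vep^{10/9},\qquad T=\frac{\tau_*}{8\pi\vep}.
\]

Let $\ell=2\sqrt{1-r^2}$, and let $B_i$ be the open unit ball centered at $(i\ell,0,0)$, $1\le i\le N$. Then $B_i=\{|x|^2<h_i(x_1)\}$ with $h_i$ affine. Let $h$ be the convolution of $\max_ih_i$ with an even nonnegative mollifier supported in $[-\vep^5,\vep^5]$, and put
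\[
\Omega=\{x:|x|^2<h(x_1)\}.
\]
This is a smooth connected domain of diameter at most $2N$, and it contains every $B_i$. The planes $x_1=(i+\frac12)\ell$, $1\le i<N$, cut it into chambers $\Omega_1,\dots,\Omega_N$. The chambers are separated by discs $D_i$ of area $8\pi\kappa\vep+O(\vep^5)$. Let $\varrho(x)$ be the distance from $x$ to the set of centers of these discs. Where $\varrho>2r$, the domain coincides with $\bigcup B_i$. We need two further properties.

\smallskip
\noindent(G1) The layer $\Lambda=\{x\in\Omega:{\rm dist}(x,\pa\Omega)\le\vep^4\}$ lies within $2\vep^4$ of the spheres $\pa B_i$. Hence $|\Lambda|\le C\vep^4$, and every line meets $\Lambda$ in a set of length at most $C\vep^2$. Also $D_i\cap\Lambda$ has area at most $C\vep^{5/2}$, and $D_i\setminus\Lambda\subset B_i\cap B_{i+1}$.

\smallskip
\noindent(G2) For every $x\in\bar\Omega$ there is a cap $\Sigma(x)\subset\Sp^2$, of size independent of $x$ and $\vep$, such that $x+t\omega\in\Omega$ for $\omega\in\Sigma(x)$ and $0<t\le\frac12$.

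\smallskip
Property (G2) is clear on $\bigcup\bar B_i$. For any other point, put the origin at the center of the nearest disc. By symmetry we may take $x=(x_1,\bar x)$ with $0\le x_1\le\vep^5$ and $|\bar x|\ge r$. Here $\Omega$ is given by $r^2+\ell k(x_1)-x_1^2-|\bar x|^2>0$, where $k$ is the mollified absolute value. Move to $x+t(1,w)$ with $|w|\le\frac12$ and $w\cdot\bar x\le-\frac14|\bar x|$. The left-hand side then increases by at least
\[
\ell(t-\vep^5)_++t\big(\tfrac r2-2\vep^5\big)-\tfrac54t^2,
\]
which is positive for $0<t\le1$.

Next let $p>0$ be a very small number with $T/p\in\Z$. For $x\in\pa\Omega\cap\pa\Omega_i$ put
\[
\theta^0(t,x)=\begin{cases}s^2&\text{if }0\le t-jp\le2\kappa\vep p\,a_i(8\pi\vep jp)\text{ for some }j\in\Z,\\1&\text{otherwise.}\end{cases}
\]
Let $A=1+2\kappa\max_{i,\tau}a_i(\tau)$ and $E=p\Z+[-A\vep p,A\vep p]$. By mollification, choose a $T$-periodic $\theta\in C^\infty(\R\times\pa\Omega)$ such that
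\begin{equation}\label{theta}
s^2\le\theta\le1,\qquad\theta=1\text{ for }t\notin E,\qquad
\big|\{\theta\ne\theta^0\}\cap([0,T]\times\pa\Omega)\big|\le\vep.
\end{equation}

Put $e(t,x,v)=\Fi_E(t-\tb(x,v))$, which is constant along characteristics. Let $\CO=(\Omega\setminus\Lambda)\cup\pa\Omega$. In estimates on $\CO$, velocity integrals at a boundary point are taken over $v\cdot n>0$.

\begin{lemma}\label{lemE}
Fix $\vep$ and a compact set $\Psi\subset L^1(\R^3)$ of nonnegative functions. If $p$ is small enough, then
\[
\int e(t,x,v)\psi(v)\,\dd v\le2A\vep\int\psi\,\dd v+\vep^2\qquad(t\in\R,\ x\in\CO,\ \psi\in\Psi).
\]
The same bound holds for all $x\in\Omega$ if the left-hand integral is restricted to $|v|\tb\ge\vep^4$.
\end{lemma}

\begin{proof}
It suffices to show that the left-hand side is at most $2A\vep\int\psi$ plus an error which tends to zero with $p$, uniformly in $(t,x)$. By compactness and density we may take a single $\psi\in C_c(\R^3\setminus\{0\})$.

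On a fixed ray in velocity space, the distance $L=|v|\tb$ is constant. On that ray, $e$ is a periodic function of $1/|v|$ with period $p/L$ and mean $2A\vep$. So the claim holds for the rays with $L\ge\sqrt p$. For small $p$ these include all rays with $L\ge\vep^4$, and hence all rays when $x\in\Omega\setminus\Lambda$. When $x\in\pa\Omega$, the remaining rays satisfy $v\cdot n\le C_\vep\sqrt p\,|v|$, and their contribution tends to zero.
\end{proof}

Let $\Psi$ consist of $W$, $|v|W$, $W\Fi_{|v|>\sqrt\vep}$, $(1+|v|)\mu$, and the functions
\[
\psi_v(v')=\frac{2W(v')}{|v-v'|}\int_{(u'-v)\perp(v'-v)}W\,\dd S,\qquad|v|\le3.
\]
For fixed $\vep$, the $\psi_v$ are uniformly integrable and depend continuously on $v$ wherever $v'\neq v$. Hence $\Psi$ is compact. We fix $p=p(\vep)\le\vep$ by Lemma \ref{lemE}.

\subsection{A priori $L^\infty$ estimate and global solutions}

Writing $F=\vep f$, we have to solve
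\begin{equation}\label{BEf}
\pa_tf+v\cdot\nabla_xf=\vep Q(f,f),\qquad f|_{\gamma_-}=\mu_\theta J,\qquad J=\int_{v\cdot n>0}f\,v\cdot n\,\dd v.
\end{equation}
For a constant $K\ge4$, to be chosen independently of $\vep$, define
\begin{gather*}
P=C_1Ks^{-1/2}\,e\,W\Fi_{|v|\le2},\qquad g=KW+P,\\
G(t,x,v)=\vep\int_0^{\tb}Q^+(g,g)(t-\tau,x-\tau v,v)\,\dd\tau,\qquad R=\vep^{1/3}W+P+G.
\end{gather*}
These functions have period $p$ in $t$. The term $P$ will dominate the molecules emitted during a cold pulse, and $G$ those which have collided since leaving the wall.

\begin{lemma}\label{lemG}
For fixed $K$ and small $\vep$ we have $K\mu+R\le g$ and
\begin{equation}\label{Rsmall}
\int(|v|+\Fi_{|v|>\sqrt\vep})R\,\dd v=o(1)\qquad\text{on }\R\times\CO.
\end{equation}
Along every characteristic segment in $\Omega$ with velocity $v$,
\begin{equation}\label{depth}
\vep\int\nu[g]\,\dd t\le C\vep^{4/9}(1+|v|^{-1}).
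\end{equation}
\end{lemma}

\begin{proof}
Let $x\in\Omega\setminus\Lambda$. Lemma \ref{lemE} and \eqref{W1} give $\int P\,\dd v\le C\vep/s$. For $|v|\le3$, we get from \eqref{car}, Lemma \ref{lemE} and \eqref{W3} that
\[
Q^+(g,g)\le CQ^+(W,W)+Cs^{-1}Q^+(eW,W)\le C\vep s^{-3/2}|v|W.
\]
Here we used that $s\le\vep$, and that $|v|W$ is bounded below for $|v|\le3$. For $|v|\ge3$ the same final bound follows from \eqref{W3} and \eqref{W4}.

In $\Lambda$ we use $g\le Cs^{-1/2}W$, which gives $Q^+(g,g)\le Cs^{-3/2}|v|W$. Since $|v|\,\dd\tau$ is arc length, (G1) yields
\[
G\le C\vep(\vep+\vep^2)s^{-3/2}W\le C\vep^{1/3}W.
\]
As $\mu\le W/2$, this proves $K\mu+R\le g$. By \eqref{W1} and Lemma \ref{lemE}, the integral in \eqref{Rsmall} is at most $C(\vep^{1/3}+\vep s^{-1/2})\vep^{-1/4}=o(1)$.

Finally, $\int(1+|u|)g\,\dd u$ is at most $Cs^{-1/2}$ outside $\Lambda$ and at most $Cs^{-1}$ in $\Lambda$. Together with (G1) and $\vep s^{-1/2}=\vep^{4/9}$, this gives \eqref{depth}.
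\end{proof}

We call $f_0$ \emph{admissible} if
\[
0\le f_0\le\tfrac K2\mu+R(0,\cdot,\cdot),\qquad\iint f_0\,\dd v\dd x=\kappa N\bar m.
\]
The admissible functions form a convex set, which is compact and metrizable in the weak topology of $L^1$.

\begin{proposition}\label{propE}
There is $K\ge4$ such that the following holds for small $\vep$. Every admissible $f_0$ is the initial value of a global solution of \eqref{BEf} with
\[
0\le f\le K\mu+R,\qquad J\le K.
\]
It is unique among solutions bounded by a multiple of $W$ on bounded time intervals. Moreover $f(T)$ is admissible, and $f_0\mapsto f(T)$ is weakly continuous.
\end{proposition}

\begin{proof}
\underline{Step 1}. We first replace $J$ in the boundary condition by $\hat J=\min\{J,K\}$. We also set $\hat J=K/2$ for $t<0$. Starting from $f^0=0$, solve
\[
(\pa_t+v\cdot\nabla_x+\vep\nu[f^l])f^{l+1}=\vep Q^+(f^l,f^l),\qquad f^{l+1}|_{\gamma_-}=\mu_\theta\hat J^{l+1},\qquad f^{l+1}(0)=f_0.
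\]
Each of these problems is solved by monotone iteration in the boundary term.

Suppose $0\le f^l\le g$. Integration along characteristics, \eqref{W2} and \eqref{theta} show that $f^{l+1}$ satisfies
\begin{equation}\label{upper}
0\le f(t,x,v)\le\hat J(t-\tb,\xb)\mu(v)+R(t,x,v).
\end{equation}
For $\tb>t$ this uses $(\pa_t+v\cdot\nabla_x)R=\vep Q^+(g,g)$. In particular $f^{l+1}\le g$.

The truncated boundary condition does not increase $L^1$ distances. Thus the function $D(t)=\limsup_{l,l'\to\infty}\|(f^l-f^{l'})(t)\|_{L^1}$ satisfies, after splitting velocities at $|v|=L\ge1$,
\[
D(t)\le C_\vep\int_0^t\big(LD(t')+e^{-L^2/4}\big)\,\dd t'.
\]
By Gronwall's inequality, and letting $L\to\infty$, we get $D=0$. So $f^l$ and $(\pa_t+v\cdot\nabla_x)f^l$ converge in $L^1$, locally in time. Along a subsequence the traces then converge almost everywhere, and they are dominated by $g$. The limit $f$ solves the truncated problem, satisfies \eqref{upper}, and has nonincreasing mass. The same $L^1$ estimate proves the uniqueness statement.

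\smallskip
\underline{Step 2}. We show that the truncation is never active. By \eqref{upper} and \eqref{Rsmall},
\begin{equation}\label{flux}
J(t,x)\le\int_{v\cdot n>0}\hat J(t-\tb,\xb)\mu(v)\,v\cdot n\,\dd v+o(1).
\end{equation}
Let $\mathcal V(x)=\{v:1\le|v|\le2,\ -v/|v|\in\Sigma(x)\}$. On this set $\frac14\le\tb\le2N$. Its measure under the probability $\mu\,v\cdot n\,\dd v$ is at least some $c_*>0$ independent of $x$ and $\vep$.

Let $Z(t)$ be the essential supremum of $\hat J$ over $(-\infty,t]\times\pa\Omega$. Then \eqref{flux} gives
\[
Z(t)\le(1-c_*)Z(t)+c_*Z(t-\tfrac14)+o(1).
\]
Hence $Z(2N)\le K/2+o(1)$.

For later times we use the mass. By (G2) and \eqref{depth}, at least half of the mass emitted with $-v\in\mathcal V(x)$ is still in flight, without having collided, after a time $\frac14$. So the integral of $\hat J$ over $([t-\frac14,t]\setminus E)\times\pa\Omega$ is bounded by a constant independent of $K$, for $t\ge\frac14$. The times in $E$ add only $O(K\vep)$. Using \eqref{jac} on $\mathcal V(x)$, we obtain from \eqref{flux}
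\[
J(t,x)\le(1-c_*)Z(t)+C_2+o(1)\qquad(t\ge2N),
\]
with $C_2>0$ independent of $K$. Take $K=\max\{4,4C_2/c_*\}$. It follows that $Z\le K/2+o(1)$ for all times. Therefore
\[
J<K\ \text{ for }t\ge0,\qquad J\le K/2\ \text{ for }t\ge2N.
\]
Thus $f$ solves \eqref{BEf} and conserves mass.

At time $T$, \eqref{upper} gives the admissible bound unless $0\le T-\tb\le2N$. In that case $f\le K\mu+P+G$ and $|v|\le C\vep$, so that $K\mu\le\vep^{1/3}W$. Hence $f(T)$ is admissible.

\smallskip
\underline{Step 3}. Let admissible data converge weakly, and let $f_l$ be the solutions. They are bounded by $C_\vep W$, and their transport derivatives by $C_\vep(1+|v|)W\in L^2(\R^3)$. Pass to a weakly convergent subsequence. By Lemma \ref{lemA} and the domination, velocity averages converge strongly.

For a test function $\phi$, the integral $\int Q(f_l,f_l)\phi\,\dd v$ has the form $\iint f_l(v)f_l(u)\Gamma(v,u)\,\dd u\dd v$ with $\Gamma$ continuous and of linear growth. It therefore passes to the limit. The traces and the values at $t=0$ and $t=T$ converge weakly, and the boundary condition is linear. So the limit is the unique solution with the limiting datum.
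\end{proof}

\subsection{Convergence to the reduced problem}

Let $\chi:\R\to[0,1]$ be Lipschitz, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define
\begin{gather*}
\chi_i(x,v)=\Fi_{\Omega_i}(x)\,\chi\big(\vep^{-1/20}\varrho(x)\big)\,\chi\big(\vep^{19/18}\tf(x,v)\big),\qquad1\le i\le N,\\
\chi_0=\Fi_{|v|\le\sqrt\vep}-\sum_{i=1}^N\chi_i.
\end{gather*}
If $i\ge1$ and $\chi_i\ne0$, then $|v|\le2N\vep^{19/18}$. Since $v\cdot\nabla_x\tf=-1$, it follows that
\begin{equation}\label{chi}
0\le\chi_i\le\Fi_{|v|\le\sqrt\vep},\qquad|v\cdot\nabla_x\chi_i|\le C\vep^{\frac{19}{18}-\frac1{20}}=o(\vep),\qquad0\le i\le N.
\end{equation}
The total, fast and slow masses are
\[
m_i=\frac1\kappa\int_{\Omega_i}\int f,\qquad z_i=\frac1\kappa\int_{\Omega_i}\int_{|v|>\sqrt\vep}f,\qquad c_i=\frac1\kappa\iint f\chi_i.
\]
We write $c=(c_1,\dots,c_N)$. The remaining slow mass $c_0$ is an error term, and
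\begin{equation}\label{split}
0\le m_i-c_i-z_i\le c_0.
\end{equation}
In this subsection $f$ is any solution given by Proposition \ref{propE}.

\begin{lemma}\label{lemF}
For almost every $t\ge\vep^{-1/2}$ the following hold.
\begin{itemize}
\item[(a)] $J(t',x)=z_i(t)+o(1)$ for $x\in\pa\Omega\cap\pa\Omega_i$ with $\varrho(x)\ge\vep^{1/4}$, uniformly for $t'-t$ in bounded sets.
\item[(b)] $\nu[f](t,x,0)=8\pi z_i(t)+o(1)$ for $x\in\Omega_i\setminus\Lambda$ with $\varrho(x)\ge\vep^{1/20}$.
\item[(c)] $\int_{D_i}\int v_1f\,\dd v\dd S=8\pi\kappa\vep\,(z_i-z_{i+1})(t)+o(\vep)$.
\item[(d)] $\nu[f](t,x,v)\ge C^{-1}\min_iz_i(t)-o(1)$ for $x\in\Omega$ and $|v|\le\frac12$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $J=0$ for $t<0$. By \eqref{depth},
\begin{equation}\label{lower}
f\ge J(t-\tb,\xb)\,\mu\,(1-e)\exp\big(-C\vep^{4/9}(1+|v|^{-1})\big).
\end{equation}
Combine this with \eqref{upper}, \eqref{Rsmall} and Lemma \ref{lemE}, and note that $\tb>t$ implies $|v|<2N/t$. For $t\ge\frac12\vep^{-1/2}$ and $x\in\CO$ we get
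\begin{equation}\label{free}
\int(|v|+\Fi_{|v|>\sqrt\vep})\,\big|f-J(t-\tb,\xb)\mu\big|\,\dd v=o(1).
\end{equation}
The bounds used hold along almost every characteristic, so \eqref{free} also applies to the traces on $D_i\setminus\Lambda$.

Call a boundary point regular if $\varrho\ge\vep^{1/4}$ there. From a regular point of $\pa B_i$, the region $\{\varrho\le2r\}$ is seen under a solid angle $o(1)$. Hence \eqref{free} gives $J=\mathcal RJ+o(1)$ at such points, where $J$ is extended by zero to $\pa B_i\setminus\pa\Omega$.

Take any sequence $\vep_l\to0$, corresponding solutions, and times $t_l\ge\vep_l^{-1/2}$ at which \eqref{free} holds. A subsequence of $J(t_l+\cdot,\cdot)$ converges weakly-$*$ on $\R\times\pa B_i$, identified with $\R\times\Sp^2$. By Lemma \ref{lemR} the limit is a constant $J_\infty$, and the convergence is uniform on regular points, locally in time. The mass in $\Lambda$ is at most $C\vep^4/s$. So \eqref{free} and the definition of $\kappa$ give $z_i(t_l)\to J_\infty$. This proves (a).

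From a point as in (b), all backward rays outside a solid angle $o(1)$ end at regular points of $\pa B_i$. Since $\int|v|\mu\,\dd v=4$, (b) follows from (a) and \eqref{free}.

From a point of $D_i\setminus\Lambda$, a backward ray with $v_1\ge\vep^{1/8}|v|$ runs in $B_i$ for a length at least $\vep^{1/8}$. Outside a solid angle $o(1)$, it ends at a regular point of $\pa B_i$. The same holds for $v_1\le-\vep^{1/8}|v|$ and $B_{i+1}$. The flux through $D_i\cap\Lambda$ is at most $C\vep^{5/2}s^{-1/2}=o(\vep)$. This gives (c).

For (d), integrate \eqref{lower} over $\mathcal V(x)$. Outside a subset of measure $o(1)$, the point $\xb$ is regular because $|x-\xb|\ge\frac12$, and $e=0$ by Lemma \ref{lemE}. Now use (a).
\end{proof}

\begin{proposition}\label{propC}
Let $(\hat m,\hat c)$ solve \eqref{ode} with initial value $(m,c)(0)$. Then
\begin{equation}\label{conv}
\sup_{0\le t\le T}\Big\{\big|(m,c)(t)-(\hat m,\hat c)(8\pi\vep t)\big|+c_0(t)\Big\}\le Cc_0(0)+o(1).
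\end{equation}
If in addition $\nu[f]\ge\nu_0>0$ for $T/2\le t\le T$ and $|v|\le\frac12$, then
\begin{equation}\label{junk}
c_0(T)\le e^{-\nu_0\vep T/2}c_0(0)+o(1).
\end{equation}
\end{proposition}

\begin{proof}
Call a function of $t$ \emph{negligible} if its integrals over all subintervals of $[0,T]$ are uniformly $o(1)$. Functions of size $o(\vep)$ are negligible. So are functions of size $O(\vep)$ supported in $[0,\vep^{-1/2}]$.

By \eqref{Rsmall} and (G1), the flux through $D_i$ is always $O(\vep)$. Conservation of mass and Lemma \ref{lemF}(c) therefore give
\begin{equation}\label{meq}
\frac{\dd m}{\dd t}=8\pi\vep\,\Delta z+\text{negligible}.
\end{equation}
For $0\le i\le N$, integration along characteristics gives
\begin{multline}\label{green}
\kappa\frac{\dd c_i}{\dd t}=\iint f\,v\cdot\nabla_x\chi_i-\int_{\gamma_+}f\chi_i\,\dd\gamma+\int_{\gamma_-}J\mu_\theta\chi_i\,\dd\gamma\\
+\vep\iint Q^+(f,f)\chi_i-\vep\iint\nu[f]f\chi_i.
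\end{multline}
The first term is $o(\vep)$ by \eqref{chi}. The second vanishes for $i\ge1$ and is nonpositive for $i=0$. The layer $\Lambda$ contributes at most $C\vep^5s^{-2}=o(\vep)$ to the last two terms. In estimating them we may thus assume $x\notin\Lambda$.

\smallskip
\emph{Gain term.} The part of a sphere which lies in a ball of radius $\sqrt\vep$ has area at most $4\pi\vep$. Hence, for $|v|\le|u|$,
\begin{align*}
\int|(v-u)\cdot\omega|\Fi_{|v'|\le\sqrt\vep}\,\dd\omega
&\le C\min\Big\{|v-u|,\frac\vep{|v-u|}\Big\}\\
&\le C|u|\big(\sqrt\vep+\Fi_{|u-v|\le\vep^{1/4}}\big).
\end{align*}
By $f\le K\mu+R$ and \eqref{Rsmall}, the integral of the last expression against $f(u)\,\dd u$ is $o(1)$, uniformly in $v$. The left-hand side is symmetric in $u$ and $v$, and the mass is bounded. So the gain term is $o(\vep)$.

\smallskip
\emph{Loss term.} We have $|\nu[f](v)-\nu[f](0)|\le2\pi|v|\int f\,\dd u$, and $\int_{|v|\le\sqrt\vep}|v|f\,\dd v=o(1)$ by \eqref{Rsmall}. Up to an error $o(\vep)$, we may therefore replace $\nu[f](v)$ by $\nu[f](0)$, which is bounded. By Lemma \ref{lemF}(b), the last term of \eqref{green} equals $-8\pi\kappa\vep z_ic_i$ up to a negligible function, for $i\ge1$.

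\smallskip
\emph{Emission.} The points where $\theta=1$ contribute $O(\vep^2)$. By \eqref{theta}, the points where $\theta\ne\theta^0$ contribute at most $K\vep$ over the whole period. The remaining subset of $[0,T]\times\pa\Omega$, where $\theta=\theta^0=s^2$, has bounded measure. Its part with $t\le\vep^{-1/2}$ or $\varrho\le2\vep^{1/20}$ has measure $o(1)$.

At its other points on $\pa\Omega_i$ we have $\tf\ge2|v\cdot n|/|v|^2$. Since $s\ll\vep^{19/18}$,
\[
\int_{v\cdot n<0}\mu_{s^2}\chi_i\,|v\cdot n|\,\dd v=1-o(1).
\]
So the emission term is negligible for $i=0$. For $i\ge1$, Lemma \ref{lemF}(a) shows that $J$ and $z_i$ are within $o(1)$ of a common constant on each interval $[jp,(j+1)p]$. By the definition of $\theta^0$, the emission term equals $4\pi\cdot2\kappa\vep a_iz_i$ up to a negligible function.

\smallskip
We have shown that
\begin{equation}\label{ceq}
\frac{\dd c}{\dd t}=8\pi\vep\big(a(8\pi\vep t)-c\big)z+\text{negligible},
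\qquad
\frac{\dd c_0}{\dd t}\le-\frac\vep\kappa\iint\nu[f]f\chi_0+S(t),
\end{equation}
where $S\ge0$ and $\int_0^TS\,\dd t=o(1)$. The inequality gives \eqref{junk} and $c_0(t)\le c_0(0)+o(1)$. Estimate \eqref{conv} then follows from \eqref{split}, \eqref{meq}, \eqref{ceq} and Gronwall's inequality, since $8\pi\vep T=\tau_*$ is fixed.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

We may assume $\eta<1$. Apply Proposition \ref{propODE}, with tolerance $\eta/4$, to a continuous extension of $(1-\eta/2)\varphi$. This fixes $\beta$, $\tau_*$ and $\alpha$. Choose $\bar m\ge4$ such that $a=\bar m\Fi-\alpha>0$, extend $a$ periodically, and take $K$ from Proposition \ref{propE}.

Put $Y(f)=\beta^{-1}(m(f)-\bar m\Fi)$. Let $\CK_0$ be the set of admissible functions satisfying
\begin{equation}\label{K0}
|Y(f)|\le1,\quad(m-c)(f)\in[\tfrac12,\tfrac32]^N,\quad c_0(f)\le\delta,\quad f\le H\ \text{ for }|v|\le\tfrac12.
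\end{equation}
This set is convex and weakly compact. We shall choose $\delta$ small, then $\vep$ small, and finally $H$ large.

Consider the solutions of \eqref{ode2} with the initial values allowed in Proposition \ref{propODE}. By compactness, they satisfy $z_i\ge2z_*$ on $[0,\tau_*]$ for some $z_*>0$. Choose $\delta$ so small that, for small $\vep$, the right-hand side of \eqref{conv} is at most $\frac1{10}\min\{\beta\eta,z_*\}$ whenever $c_0(0)\le\delta$. For $f_0\in\CK_0$ we then have
\begin{equation}\label{step}
\big|Y(f(T))-(1-\tfrac\eta2)\varphi(\Pi Y(f_0))\big|\le\tfrac\eta2,\qquad
|(m-c)(f(T))-\Fi|\le\tfrac12,
\end{equation}
and $z_i\ge z_*$ on $[0,T]$. Thus the first two conditions in \eqref{K0} hold at time $T$.

By Lemma \ref{lemF}(d), $\nu[f]\ge\nu_0$ for $T/2\le t\le T$ and $|v|\le\frac12$, with $\nu_0>0$ independent of $\vep$. The number $\lambda_*=e^{-\nu_0\vep T/2}<1$ is also independent of $\vep$. So \eqref{junk} gives
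\[
c_0(T)\le\lambda_*\delta+o(1)\le\delta
\]
for small $\vep$.

For $|v|\le\frac12$, the boundary values and $Q^+(f,f)\le C_\vep|v|W$ are bounded by a constant $C_\vep$ independent of $H$. Integration along characteristics gives, for these velocities,
\[
f\le H+C_\vep\ \text{ on }[0,T],\qquad f(T)\le\lambda_*H+C_\vep.
\]
For large $H$ the last condition in \eqref{K0} is therefore preserved. Hence $f(T)\in\CK_0$. Together with $f\le C_\vep W$, this also bounds $\|f(t)\|_*$ uniformly for $t\ge0$.

For $Y\in\BB\subset V_1$ define
\[
f_Y=\sum_{i=1}^N\frac{4\pi}{3|\Omega_i|}\Fi_{\Omega_i}(x)\Big(\mu(v)+(\bar m-1+\beta Y_i)\,s\mu_{s^2}(v)\Big).
\]
Since $\int s\mu_{s^2}\,\dd v=\int\mu\,\dd v$, we have $Y(f_Y)=Y$. Moreover $(m-c)(f_Y)=\Fi+o(1)$ and $c_0(f_Y)=o(1)$. By \eqref{W2}, $s\mu_{s^2}\le C_1\vep^{5/9}W$, so
\[
f_Y\le\tfrac K2\mu+\tfrac12\vep^{1/3}W
\]
for small $\vep$. After increasing $H$, all $f_Y$ belong to $\CK_0$. If $|Y|<1$, the admissible upper bound and the conditions \eqref{K0} persist under nonnegative perturbations of $f_Y$ which keep the mass and are small in $\|\cdot\|_*$.

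Finally put $\CK=\vep\CK_0$, $F_Y=\vep f_Y$ and
\[
X(F)=\Pi Y(F/\vep)=\beta^{-1}\Pi m(F/\vep).
\]
This observable is a linear combination of the masses in the chambers. Assertion (i) follows from Proposition \ref{propE} and the invariance of $\CK_0$. Assertions (ii) and (iii) follow from \eqref{step} and the properties of $f_Y$. \qed

\section{Chaotic and subharmonic solutions}

\noindent{\it Proof of Theorem \ref{thm2}.} Choose disjoint compact intervals $I_1,\dots,I_k\subset[-\frac12,\frac12]$ of positive length. Let $\varphi:[-1,1]\to[-1,1]$ be continuous, equal to $-1$ at their left endpoints and to $1$ at their right endpoints. Apply Theorem \ref{thm1} with $d=1$ and $\eta=\frac14$.

Fix $F^\pm\in\CK$ with $X(F^\pm)=\pm1$. For $F\in\CK$ and $|y|\le\frac12$, define
\[
U(F,y)=\begin{cases}
F+\dfrac{y-X(F)}{1-X(F)}\,(F^+-F)&\text{if }X(F)\le y,\\[3mm]
F+\dfrac{X(F)-y}{1+X(F)}\,(F^--F)&\text{if }X(F)\ge y.
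\end{cases}
\]
The map $U$ takes values in $\CK$ and is continuous for the weak topology. It satisfies $X(U(F,y))=y$, and $U(F,y)=F$ when $X(F)=y$.

Let $\mathbb I$ be $\Z$, or $\Z/q\Z$ if the given sequence has period $q$. Let $\pi_j$ be the nearest-point projection of $\R$ onto $I_{\sigma_j}$. On the compact convex set $\prod_{j\in\mathbb I}(\CK\times I_{\sigma_j})$, consider the continuous map $(F_j,y_j)\mapsto(\tilde F_j,\tilde y_j)$ given by
\[
\tilde F_{j+1}=\CP U(F_j,y_j),\qquad\tilde y_j=\pi_j\big(y_j+y_{j+1}-X(\tilde F_{j+1})\big).
\]
By the Schauder--Tychonoff theorem, a continuous self-map of a nonempty compact convex subset of a Hausdorff locally convex space has a fixed point. Let $(F_j,y_j)$ be one.

Suppose that $y_j$ is the left endpoint of $I_{\sigma_j}$. Then \eqref{main} gives $X(F_{j+1})\le-\frac34<y_{j+1}$, so $\tilde y_j>y_j$, a contradiction. The right endpoint is excluded in the same way. Hence every $y_j$ is an interior point, and $\tilde y_j=y_j$ forces $X(F_{j+1})=y_{j+1}$. It follows that $U(F_j,y_j)=F_j$, and therefore
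\[
F_{j+1}=\CP F_j,\qquad X(F_j)\in I_{\sigma_j}\qquad\text{for all }j\in\mathbb I.
\]
Joining the solutions which start from $F_j$ at time $jT$ gives the required solution on $\R$. It has period $qT$ when $\mathbb I=\Z/q\Z$.

Different sequences give different solutions. If a solution has period $q'T$, then its sequence has period $q'$. This proves the assertions on the number of periodic solutions and on their periods.

Finally, the set of $F\in\CK$ with $X(\CP^jF)\in\bigcup_lI_l$ for all $j\ge0$ is compact and $\CP$-invariant. Its itinerary map is a continuous semiconjugacy onto the one-sided full shift on $k$ symbols. Hence the topological entropy of $\CP$ is at least $\log k$. \qed

\medskip
\noindent{\it Proof of Corollary \ref{cor}.} Choose disjoint intervals $I_l=[y_l-\eta,y_l+\eta]\subset(-1,1)$ for $l\in\Z/q\Z$. Let $\varphi:[-1,1]\to[-1,1]$ be continuous, with $\varphi=y_{l+1}$ on $I_l$, and apply Theorem \ref{thm1}.

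By (iii), all nonnegative data of the same mass near $F_{y_0}$ lie in $\CK$ and have $X\in I_0$. By \eqref{main} and induction, their solutions satisfy $X(F(jT))\in I_{j\bmod q}$. Since $X$ is continuous on $L^1$, the sequence $F(jT)$ does not converge in $L^1$. \qed

\end{document}
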